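# A Plancherel filtration for the Hecke algebra of a reductive p-adic group

Claude

*Autonomous unpublished manuscript*

**Abstract:** We locate the Hecke algebra of an arbitrary reductive p-adic group inside Harish-Chandra's Plancherel decomposition. It has a filtration by ideals indexed by the discrete series of Levi subgroups, and we prove a Paley–Wiener theorem for each quotient. This gives a semi-orthogonal decomposition of the derived category of smooth representations, and a BGG reciprocity for the Langlands classification.

&nbsp;

Let $F$ be a non-archimedean local field of any characteristic and $G$ the group of $F$-points of a connected reductive group. Representations are smooth and complex. Choose a maximal split torus $A_0$ and a special maximal compact subgroup $K$ in good position. All Levi and parabolic subgroups will contain $A_0$. We give $a_0^*=X^*(A_0)\otimes\mathbb R$ a scalar product invariant under the Weyl group $W^G$, and write $X(M)$ for the torus of unramified characters of a Levi subgroup $M$.

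The absolute value of the central character of an irreducible representation $\sigma$ of $M$ defines an element $\operatorname{Re}\sigma$ of $a_M^*\subset a_0^*$. Call $\sigma$ *discrete* if an unramified twist of it is square-integrable modulo the centre. If $\rho$ is its cuspidal support, its *height* is
$$h(\sigma)=\|\operatorname{Re}\rho-\operatorname{Re}\sigma\|.$$
Cuspidal representations have height $0$. The height depends only on the *class* $d$ of $(M,\sigma)$ modulo $W^G$ and unramified twists, and we also write $h(d)$.

Let $i_P^G$ and $r_P^G$ be the normalized induction and Jacquet functors. For $P=MU$, all the representations $i_P^G(\sigma\otimes\chi)$, $\chi\in X(M)$, act on one space $i_{P\cap K}^KE_\sigma$. We use the rational intertwining operators $J_{P'|P}(\sigma)$ and the translations $\lambda(w):i_P^G\sigma\to i_{wP}^G(w\sigma)$ as in [W] and [H]. The Fourier transform of $f\in C_c^\infty(G)$ is $\widehat f(P,\sigma)=(i_P^G\sigma)(f)$.

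The Paley–Wiener theorem of Bernstein and Heiermann [H] describes $C_c^\infty(G)$ by means of the cuspidal $\sigma$. Harish-Chandra's Plancherel theorem [W] uses all discrete $\sigma$, and splits the Schwartz algebra into a direct sum over the classes $d$. The Hecke algebra does not split in this way, and its cuspidal description does not show where the discrete series lie in it. We shall see that it is triangular with respect to height, and compute the diagonal.

A *rational family of height $c$* is a collection of rational maps $\chi\mapsto\varphi(P,\sigma\otimes\chi)\in\operatorname{End}(i_{P\cap K}^KE_\sigma)$, given for all $P=MU$ and all discrete $\sigma$ of height $c$, such that:

1) $\varphi(P,\sigma\otimes\chi)$ depends only on the representation $\sigma\otimes\chi$, compatibly with isomorphisms;

2) all the components are bi-invariant under one compact open subgroup;

3) $\lambda(w)\varphi(P,\sigma)=\varphi(wP,w\sigma)\lambda(w)$ for $w\in W^G$;

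4) $J_{P'|P}(\sigma)\varphi(P,\sigma)=\varphi(P',\sigma)J_{P'|P}(\sigma)$, as rational maps.

A pair $(P,\sigma)$, with $\sigma$ discrete, is *dominant* if $\langle\operatorname{Re}\sigma,\alpha\rangle\ge0$ for all roots $\alpha$ of $U$. The roots with strict inequality are then those of the unipotent radical of a parabolic subgroup $Q=LU_Q\supset P$. Put $P^\sigma=(P\cap L)\overline U_Q$. The operator $J_{P^\sigma|P}$ is regular at $\sigma$ and invertible as a rational map ([W], IV.2–3).

**(0.1) Theorem:** *For a rational family $\varphi$ of height $c$, the following are equivalent:*

*(a) there is $f\in C_c^\infty(G)$ whose Fourier transform equals $\varphi$ in height $c$ and vanishes in all heights $>c$;*

*(b) for every dominant pair $(P,\sigma)$ of height $c$, the map*
$$\chi\longmapsto\varphi(P,\sigma\otimes\chi)\circ J_{P^\sigma|P}(\sigma\otimes\chi)^{-1}$$
*is regular at $\chi=1$.*

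Condition (b) involves only the closed positive chamber, and no discrete series other than $\sigma$ and its twists. Applied to the successive heights, the theorem characterizes all Fourier transforms (A.3.4). For $c=0$ it says which rational wave packets built on cuspidal data have compact support.

Fix a compact open subgroup $H$ as in A.1.2, and let $\mathcal H$ be the algebra of $H$-bi-invariant functions with compact support. For a class $d$, let $\mathcal J_d$ be the algebra of $H$-bi-invariant rational families that are supported on $d$ and regular at every dominant pair. The Fourier transform is a homomorphism $\mathcal H\to\mathcal J_d$, so every $\mathcal J_d$-module gives a representation of $G$. We write $D^b$ for the bounded derived category of finitely generated modules.

**(0.2) Theorem:** *(i) $\mathcal J_d$ is the ring of invariants of a finite group acting on the global sections of a sheaf of algebras on a complex torus, locally isomorphic to a matrix algebra. Its simple modules are the standard modules of the Langlands classification attached to $d$.*

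*(ii) Let $N$ and $N'$ be finitely generated modules over $\mathcal J_d$ and $\mathcal J_{d'}$, with $h(d)\le h(d')$. For all $i$,*
$$\operatorname{Ext}^i_G(N,N')=\begin{cases}\operatorname{Ext}^i_{\mathcal J_d}(N,N')&\text{if }d=d',\\0&\text{otherwise.}\end{cases}$$

*(iii) Every finitely generated projective $\mathcal H$-module has a finite filtration whose quotients are projective modules over the $\mathcal J_d$. The categories $D^b(\mathcal J_d)$ form a semi-orthogonal decomposition of $D^b(\mathcal H)$.*

The multiplicities in these filtrations are those of the irreducible representations in standard modules (A.4.4). This is the analogue of BGG reciprocity.

Both theorems rest on a statement at one point of the Bernstein centre, whose notation is introduced in A.1. In it, $A$ is the quotient of a completion of $\mathcal H$ that retains the irreducible representations of height $\ge c$. The module $\Delta$ is $i_P^G(\sigma\otimes\chi)$ for $\chi$ in a formal neighbourhood of $1$. Finally, $\mathcal J_\sigma$ and $\Lambda_\sigma$ are the formal germs of $\mathcal J_d$ and of condition (b).

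**(0.3) Proposition:** *Let $(P,\sigma)$ be dominant of height $c$. Put $A=A_{\ge c}$, $e=e_\sigma$ and $B=eAe$.*

*(i) The right $B$-module $Ae$ and the left $B$-module $eA$ are projective.*

*(ii) The functors $Ae\otimes_B-$ and $\operatorname{Hom}_B(eA,-)$ send the simple $B$-modules to the standard modules $I(\pi)$ and the costandard modules $I^-(\pi)$ respectively, where $\pi$ belongs to $\sigma$.*

*(iii) $\Delta=Ae\otimes_Be\Delta$. Multiplication and the action on $\Delta$ give isomorphisms*
$$Ae\otimes_BeA\simeq AeA\simeq\Lambda_\sigma,\qquad\operatorname{End}_{B^{op}}(Ae)\simeq\mathcal J_\sigma .$$

Part A deduces the theorems from this proposition, and Part B proves it. Part B uses nothing from Part A except section A.1.

For the Iwahori block of a split group, the model for these results is Lusztig's filtration by two-sided cells and his asymptotic algebra [L]; see also [BKK]. Up to a sign convention, $\bigoplus_d\mathcal J_d$ is the algebra that Braverman and Kazhdan [BK] proposed as an asymptotic Hecke algebra beyond the Iwahori case. Its simple modules are studied in [BK] and [Su]. Highest weight structures of the present kind were introduced in [CPS], and appear for particular affine or graded Hecke algebras and related algebras in [KX], [Ka] and [Kl]. For tempered modules of finite length, the first equality in 0.2 (ii) amounts to results of Meyer [M] and of Opdam and Solleveld [OS]. These are not used here, but B.2 follows the method of [OS]. Ordering representations by the length of their Langlands exponent is an old device ([BW], [BDK], [F], [DS]).

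To our knowledge, Theorem 0.1 and the decomposition in Theorem 0.2 are new for general groups and blocks. The proofs need no types, no Langlands parameters and no hypothesis on the residue characteristic. They take the discrete series as given: we do not classify them, and we do not compute formal degrees or multiplicities in standard modules.

&nbsp;

## A. The filtration by height

**1.** Choose a minimal parabolic subgroup $P_0$. Standard parabolic subgroups and dominant elements of $a_0^*$ refer to it.

**1.1** We recall the Langlands classification ([BW], XI.2; [R], VII.4). An irreducible representation $\pi$ is the unique irreducible quotient of a standard module $I(\pi)=i_Q^G\tau$. Here $Q=LU_Q$ is standard, $\tau$ is irreducible and tempered up to an unramified twist, and $\nu_\pi=\operatorname{Re}\tau$ is strictly positive on the roots of $U_Q$. The pair $(Q,\tau)$ is unique, and $\pi$ is the image of the convergent operator
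$$J_{\overline Q|Q}(\tau):I(\pi)\longrightarrow I^-(\pi):=i_{\overline Q}^G\tau .$$

The representation $\tau$ is a direct summand of a representation induced from a discrete $\sigma$, unique up to conjugacy in $L$ ([W], III.4.1). We say that $\pi$ *belongs to* $\sigma$ and to its $G$-conjugates, and we put $h(\pi)=h(\sigma)$. Let $z$ be the cuspidal support of $\pi$ and $\|z\|$ the norm of its real part. Then
$$\|z\|^2=h(\pi)^2+\|\nu_\pi\|^2.\tag{1}$$

The constituents of a parabolically induced representation do not depend on the parabolic subgroup with given Levi factor ([BDK], 5.4). The representation $\pi$ occurs once in $I(\pi)$, and the other constituents $\pi'$ satisfy $\|\nu_{\pi'}\|<\|\nu_\pi\|$. This is classical, and also follows from Lemma B.1. By (1), for $\sigma$ discrete:
$$\textit{every constituent of } i_P^G\sigma \textit{ belongs to }\sigma\textit{ or has height}>h(\sigma).\tag{2}$$

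**1.2** By [BD], there are arbitrarily small open subgroups $H\subset K$ such that the representations generated by their $H$-fixed vectors form a product of finitely many Bernstein blocks. The functor $V\mapsto V^H$ identifies this category with that of $\mathcal H$-modules, and we often omit it. Fix such an $H$.

The algebra $\mathcal H$ is finite over its centre $Z$. This is a finitely generated algebra, whose maximal ideals are the cuspidal supports in these blocks. Only finitely many classes $d$ have $(i_P^G\sigma)^H\neq0$ ([W], VIII.1.2), and we consider only those. For each of them, cuspidal support defines a finite morphism $X(M)\to\operatorname{Spec}Z$.

**1.3** Let $z$ be a maximal ideal of $Z$, let $\widehat Z$ be the completion at $z$, and put $\widehat A=\mathcal H\otimes_Z\widehat Z$. This ring is noetherian and semiperfect. Its modules of finite length are the representations of finite length with cuspidal support $z$. For any set of simple modules there is an idempotent that acts non-trivially on exactly these.

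Let $A_{\ge c}$ be the quotient of $\widehat A$ by the ideal generated by such an idempotent for the simple modules of height $<c$. Its modules of finite length are those whose constituents all have height $\ge c$. Define $A_{>c}$ similarly. If $\sigma$ is discrete with support $z$ and height $c$, let $e_\sigma\in A_{\ge c}$ be such an idempotent for the simple modules belonging to $\sigma$.

**1.4** Let $(P,\sigma)$ be dominant, with support $z$ and height $c$. Let $(S,\mathfrak m)$ be the completed local ring of $X(M)$ at $1$, and $\sigma_S$ the twist of $\sigma$ by the tautological character $M\to S^\times$. Put
$$\Delta=(i_P^G\sigma_S)^H,\qquad\nabla=(i_{P^\sigma}^G\sigma_S)^H .$$
These are free $S$-modules of finite rank. By (2) they are $A_{\ge c}$-modules. The operator $J_{P^\sigma|P}$ gives a map $J:\Delta\to\nabla$, which is invertible over $\operatorname{Frac}S$.

Let $W_\sigma$ be the stabilizer of the isomorphism class of $\sigma$ in $N_G(M)/M$. It acts faithfully on $S$. For $w\in W_\sigma$, compose $J_{P|wP}\circ\lambda(w)$ with an isomorphism $w\sigma\simeq\sigma$. This gives a $w$-semilinear bijection $R_w$ of $\Delta\otimes\operatorname{Frac}S$ that commutes with $\mathcal H$. Put
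$$\mathcal J_\sigma=\{\varphi\in\operatorname{End}_S(\Delta):\varphi R_w=R_w\varphi\text{ for all }w\in W_\sigma\},$$
$$\Lambda_\sigma=\{\varphi\in\mathcal J_\sigma:\varphi J^{-1}\nabla\subset\Delta\}.$$

We shall use the following theorem of Harish-Chandra ([W], V.3.1): *if $\sigma$ is discrete and unitary, conjugation by $J_{P'|P}(\sigma\otimes\chi)$ is regular at $\chi=1$, and so is its inverse.*

&nbsp;

**2. Proposition:** *The algebra $\mathcal J_d$ has the form stated in 0.2 (i) and is finite over $Z$. For every $z$, taking germs gives an isomorphism*
$$\mathcal J_d\otimes_Z\widehat Z\simeq\bigoplus_\sigma\mathcal J_\sigma .\tag{3}$$
*The sum runs over the conjugacy classes of discrete $\sigma$ in $d$ with support $z$, each represented by any dominant pair.*

*Proof:* Fix $(M,\sigma)$ in $d$. Let $\mathcal R$ be the algebra of rational maps $X(M)\to\operatorname{End}((i_P^G\sigma)^H)$. Conjugation by the operators $J_{P'|P}$ identifies the algebras obtained for the various $P$, which we call the models of $\mathcal R$. The finite group
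$$\Omega=\{(w,\chi_0)\in N_G(M)/M\times X(M):w\sigma\simeq\sigma\otimes\chi_0\}$$
acts on $X(M)$ by $\chi\mapsto\chi_0\cdot w\chi$. It acts on $\mathcal R$ by conjugation with intertwining operators. Conditions 1)–4) say that the $H$-bi-invariant rational families supported on $d$ are the elements of $\mathcal R^\Omega$.

Suppose that $P$ and $P'$ are adjacent, separated by a root $\alpha$, and let $M_\alpha\supset M$ be the corresponding Levi subgroup. The operator $J_{P'|P}(\sigma\otimes\chi)$ depends only on $\chi$ modulo $X(M_\alpha)$. Hence conjugation by it, and by its inverse, is regular outside finitely many hypersurfaces stable under $X(M_\alpha)$. On each of them $\langle\operatorname{Re}(\sigma\otimes\chi),\alpha\rangle$ is constant. The constant is not zero, since otherwise the hypersurface would contain a unitary point, contrary to 1.4.

Fix $\chi$, and choose $P$ with $(P,\sigma\otimes\chi)$ dominant. Let $\mathcal U$ be the complement in $X(M)$ of all these hypersurfaces that do not contain $\chi$. Take $\chi'\in\mathcal U$ and $P'$ with $(P',\sigma\otimes\chi')$ dominant. A minimal gallery from $P$ to $P'$ crosses only roots $\alpha$ with
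$$\langle\operatorname{Re}(\sigma\otimes\chi),\alpha\rangle\ge0\ge\langle\operatorname{Re}(\sigma\otimes\chi'),\alpha\rangle .$$
A hypersurface attached to such an $\alpha$ and containing $\chi'$ would contain $\chi$. The two numbers would then be equal and non-zero, which is impossible. So the models $P$ and $P'$ have the same elements regular at $\chi'$.

Thus regularity in a dominant model defines a sheaf of algebras $\mathcal A$ on $X(M)$. Over $\mathcal U$ it is the matrix algebra of the model $P$. It is stable under $\Omega$, and $\mathcal J_d=\Gamma(X(M),\mathcal A)^\Omega$. Finiteness over $Z$ follows from 1.2.

Completion commutes with taking $\Omega$-invariants. The orbits of $\Omega$ on $X(M)$ are the conjugacy classes of discrete representations in $d$, and the stabilizer of $\chi$ is $W_{\sigma\otimes\chi}$. This gives (3). □

&nbsp;

**3.** From now until the end of Part A we admit Proposition 0.3.

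**3.1 Lemma:** *The kernel $\mathfrak a$ of $A_{\ge c}\to A_{>c}$ maps isomorphically onto $\bigoplus_\sigma\Lambda_\sigma$, where $\sigma$ runs over the conjugacy classes with support $z$ and height $c$. It is idempotent, and projective as a left $A_{\ge c}$-module. The Ext groups between $A_{\ge c}$-modules are the same over $A_{\ge c}$ as over $\widehat A$.*

*Proof:* Put $A=A_{\ge c}$. The ideal $\mathfrak a$ is the sum of the idempotent ideals $Ae_\sigma A$. By (2), $e_\sigma$ kills the module $\Delta$ attached to any other $\sigma'$ of height $c$. By 0.3 (iii), $Ae_\sigma A$ acts faithfully on its own $\Delta$, with image $\Lambda_\sigma$. So the sum is direct and has the stated image.

Each summand $Ae\otimes_BeA$ is projective over $A$, because $eA$ is projective over $B$. Hence $\operatorname{Tor}^A_1(A/\mathfrak a,A/\mathfrak a)=\mathfrak a/\mathfrak a^2=0$, and the higher Tor groups vanish. It follows that Ext groups between $A/\mathfrak a$-modules are the same over $A/\mathfrak a$ as over $A$. The last assertion follows by induction on the finitely many heights. □

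**3.2** Let $\mathcal H_{\ge c}$ and $\mathcal H_{>c}$ be the quotients of $\mathcal H$ by the ideals of functions whose Fourier transform vanishes in heights $\ge c$ and $>c$ respectively.

**Lemma:** *One has $\mathcal H_{\ge c}\otimes_Z\widehat Z=A_{\ge c}$ and $\mathcal H_{>c}\otimes_Z\widehat Z=A_{>c}$.*

*Proof:* By flatness and (3), the first algebra is the image of $\widehat A$ in the product of the $\mathcal J_\sigma$ with $h(\sigma)\ge c$. By (2), the map to this product factors through $A_{\ge c}$.

Let $x$ be a non-zero element of $A_{\ge c}$, and let $c'$ be the largest height such that $x$ is non-zero in $A_{\ge c'}$. Then $x$ vanishes in $A_{>c'}$. By 3.1 it has non-zero image in some $\mathcal J_\sigma$ with $h(\sigma)=c'$. So the map is injective on $A_{\ge c}$. The second equality is the first one for the next height. □

**3.3** *Proof of Theorem 0.1:* Take $H$ small enough for $\varphi$, and for $f$ if it is given. Put $\mathcal J_c=\bigoplus_{h(d)=c}\mathcal J_d$. Either condition implies $\varphi\in\mathcal J_c$; for (b), this is because $J_{P^\sigma|P}$ is regular at $\sigma$.

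Let $\Lambda_c$ be the kernel of $\mathcal H_{\ge c}\to\mathcal H_{>c}$. The Fourier transform embeds it in $\mathcal J_c$, and (a) means that $\varphi\in\Lambda_c$. By 3.1 and 3.2, for every $z$,
$$\Lambda_c\otimes_Z\widehat Z=\bigoplus_\sigma\Lambda_\sigma\ \subset\ \bigoplus_\sigma\mathcal J_\sigma=\mathcal J_c\otimes_Z\widehat Z .$$
An element of a finitely generated $Z$-module lies in a submodule if and only if it does so after every completion. Hence (a) holds if and only if the germ of $\varphi$ at every dominant pair lies in $\Lambda_\sigma$. A rational function whose germ lies in $S$ is regular at $1$, so this is condition (b). □

**3.4 Corollary:** *Let $f\in\mathcal H$, and let $\varphi$ be an $H$-bi-invariant family of height $c$ with polynomial components. The following are equivalent:*

*(a) some $f'\in\mathcal H$ has the same Fourier transform as $f$ in heights $>c$, and has Fourier transform $\varphi$ in height $c$;*

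*(b) at every dominant pair of height $c$, $\varphi$ and $f$ induce the same endomorphism of $\nabla/J\Delta$.*

*The action of $f$ on $\nabla/J\Delta$ depends only on $\widehat f$ in heights $>c$.*

*Proof:* Put $\psi=\varphi-\widehat f$. By 4), $\psi(P,\cdot)J^{-1}=J^{-1}\psi(P^\sigma,\cdot)$. This is regular if and only if $\psi(P^\sigma,\cdot)$ maps $\nabla$ into $J\Delta$. Now apply 3.3 to $\psi$. The last assertion is the implication (a)⇒(b) of Theorem 0.1. □

Starting from the greatest height and descending, one obtains a complete description of the Fourier transforms of the elements of $\mathcal H$.

&nbsp;

**4.** We prove Theorem 0.2. The right $B$-module $Ae$ is projective and contains $B$ as a direct summand, so it is a finitely generated projective generator. By 0.3 (iii), the functor $Ae\otimes_B-$ is therefore an equivalence from $B$-modules to $\mathcal J_\sigma$-modules.

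**4.1** The first assertion of (i) is in section 2. By (3), a simple $\mathcal J_d$-module is a simple module over some $\mathcal J_\sigma$. By 0.3 (ii), these are the $I(\pi)$ with $\pi$ belonging to $\sigma$.

**4.2** The modules in (ii) are finite over $Z$, so Ext commutes with completion and we may work at one point $z$. Put $c=h(d)$. The completions of $N$ and $N'$ are modules over $A=A_{\ge c}$, and by 3.1 we may compute Ext over $A$.

The completion of $N$ is a direct sum of modules $Ae\otimes_BN_\sigma$, where $e=e_\sigma$. The functor $Ae\otimes_B-$ is exact and preserves projectives. So, for every $A$-module $V$,
$$\operatorname{Ext}^i_A(Ae\otimes_BN_\sigma,V)=\operatorname{Ext}^i_B(N_\sigma,eV).$$
If $V=Ae\otimes_BN'_\sigma$, then $eV=N'_\sigma$, and the right side is the Ext group over $\mathcal J_\sigma$. If $V$ is a finitely generated module over $\mathcal J_{\sigma'}$, where $\sigma'$ has height $\ge c$ and is not conjugate to $\sigma$, then $eV=0$ by (2). This proves (ii).

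**4.3** By Theorem 0.1, $\Lambda_c$ is a left ideal of $\mathcal J_c$. It is projective over $\mathcal J_c$, because its completions are sums of modules $Ae\otimes_BeA$ with $eA$ projective over $B$. The $\Lambda_c$ are the successive quotients of a finite filtration of $\mathcal H$ by two-sided ideals. Tensoring this filtration with a projective module gives the first assertion of (iii).

By (ii), the functors $D^b(\mathcal J_d)\to D^b(\mathcal H)$ are fully faithful, and their images are semi-orthogonal when ordered by height. It remains to see that they generate. Let $V$ be a finitely generated $\mathcal H_{\ge c}$-module, and consider the multiplication map
$$\Lambda_c\otimes_{\mathcal H}V\longrightarrow V .$$
Its source is a finitely generated $\mathcal J_c$-module. Its kernel and cokernel are killed by $\Lambda_c$, so they are finitely generated $\mathcal H_{>c}$-modules. Descending induction on $c$ finishes the proof. □

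**4.4** For $\pi$ irreducible, let $\Pi(\pi)$ be its projective cover over $\widehat A$, and $\widehat\Delta(\pi)$ its projective cover over $A_{\ge h(\pi)}$. By B.3, $\widehat\Delta(\pi)$ is induced from the projective cover of $\tau$ among the twists of tempered representations. It is thus a formal deformation of the standard module $I(\pi)=i_Q^G\tau$.

**Corollary:** *(i) $\Pi(\pi)$ has a finite filtration by modules $\widehat\Delta(\pi')$, in which $\widehat\Delta(\pi')$ occurs $[I(\pi'):\pi]$ times.*

*(ii) $\operatorname{Ext}^i_{\widehat A}(\widehat\Delta(\pi),I^-(\pi'))$ is $\mathbb C$ if $i=0$ and $\pi=\pi'$, and is zero otherwise.*

*Proof:* Write $\Pi(\pi)=\widehat A\varepsilon$ with $\varepsilon$ a primitive idempotent. By 3.1, it has a filtration with quotients $Ae\otimes_BeA\varepsilon$, one for each $\sigma$. The $B$-module $eA\varepsilon$ is projective. For $\pi'$ belonging to $\sigma$, it contains the projective cover of $e\pi'$ with multiplicity
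$$\dim\operatorname{Hom}_B(eA\varepsilon,e\pi')=\dim\varepsilon I^-(\pi')=[I(\pi'):\pi].$$
The functor $Ae\otimes_B-$ sends this projective cover to $\widehat\Delta(\pi')$. This proves (i).

For (ii), by 3.1 we may compute over $A_{\ge c}$, where $c$ is the smaller of the two heights. If $c=h(\pi)$, then $\widehat\Delta(\pi)$ is projective. Its Hom into $I^-(\pi')$ has dimension $[I^-(\pi'):\pi]$, which is $1$ if $\pi=\pi'$ and $0$ otherwise.

If $c=h(\pi')<h(\pi)$, write $I^-(\pi')=\operatorname{Hom}_B(eA,e\pi')$. As $eA$ is projective over $B$, the group is $\operatorname{Ext}^i_B(e\widehat\Delta(\pi),e\pi')$. It vanishes because $e\widehat\Delta(\pi)=0$. □

&nbsp;

## B. One layer of the filtration

**1.** Call $(Q,\nu)$ *positive* if $Q=LU_Q$ is standard and $\nu\in a_L^*$ is strictly positive on the roots of $U_Q$. Then $\nu$ is dominant and determines $Q$.

For $V$ of finite length, let $V[\nu]$ be the sum of the generalized eigenspaces in $r_{\overline Q}^GV$, for the split centre of $L$, whose character has real part $\nu$. It is a direct summand of $r_{\overline Q}^GV$, and the functor $V\mapsto V[\nu]$ is exact.

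**Lemma:** *Let $\pi$ be irreducible, with $I(\pi)=i_Q^G\tau$ and $\nu=\nu_\pi$. Let $(Q',\nu')$ be positive with $\|\nu'\|\ge\|\nu\|$. Let $V$ be one of $\pi$, $I(\pi)$, $I^-(\pi)$. Then $V[\nu']\simeq\tau$ if $\nu'=\nu$, and $V[\nu']=0$ otherwise.*

*Proof:* Take first $V=i_{\overline Q}^G\tau$. By the geometric lemma ([BZ], 2.12), $r_{\overline{Q'}}^GV$ has a filtration indexed by the elements $w$ of minimal length in the double cosets $W^{L'}wW^L$. The quotient indexed by $w$ is induced from the $w$-conjugate of the Jacquet module of $\tau$ along $L\cap w^{-1}\overline{Q'}w$.

Suppose that this quotient contributes to $V[\nu']$. Then $\nu'$ is the projection to $a_{L'}^*$ of some $w(\nu+\mu)$, where $\mu$ is a real exponent of the tempered twist of $\tau$ along that parabolic subgroup. The element $w$ sends positive roots of $L$ to positive roots, so $w^{-1}\nu'$ is dominant for $L$. Casselman's criterion ([W], III.2.2) then gives $\langle\mu,w^{-1}\nu'\rangle\le0$. Therefore
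$$\|\nu'\|^2=\langle w(\nu+\mu),\nu'\rangle\le\langle w\nu,\nu'\rangle\le\|\nu\|\,\|\nu'\|\le\|\nu'\|^2 .$$
Equality holds throughout, so $\nu'=w\nu$. Both $\nu$ and $\nu'$ are dominant, hence $\nu'=\nu$ and $w\in W^L$. Thus $Q'=Q$ and $w=1$, and the corresponding quotient is $\tau$.

The module $I(\pi)$ has the same constituents as $I^-(\pi)$, so the result holds for it. Finally $\pi\subset I^-(\pi)$, and $\pi[\nu]\ne0$ by Frobenius reciprocity. □

&nbsp;

**2.** In this section $\sigma$ is discrete and unitary. Let $\mathcal T_\sigma$ be the category of representations of finite length whose constituents all belong to $\sigma$. Take $H$ small enough for these constituents, and put $E_0=(i_P^G\sigma_S)^H$.

By Harish-Chandra's theorem in A.1.4, conjugation by the $R_w$ defines an action of $W_\sigma$ on $\operatorname{End}_S(E_0)$. Every automorphism of a matrix algebra over the local ring $S$ is inner. So $R_w$ has a multiple $\gamma_w$, by an element of $\operatorname{Frac}S$, that is a semilinear bijection of $E_0$. Put
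$$T=\operatorname{End}_S(E_0)^{W_\sigma}.$$
This algebra is finite over the complete local ring $S^{W_\sigma}$, and it receives a homomorphism from $\mathcal H$.

**Proposition:** *A representation of finite length with tempered constituents is a direct sum of objects of the categories $\mathcal T_\sigma$, for $\sigma$ taken up to conjugacy. The functor $V\mapsto V^H$ identifies $\mathcal T_\sigma$ with the category of $T$-modules of finite length.*

*Proof:* Let $\mathcal C$ be the Schwartz algebra of level $H$. The Plancherel theorem ([W], VII–VIII) identifies it topologically with the algebra of smooth families on the compact orbits of unitary discrete representations that satisfy conditions 1)–4). Taylor expansion at $\sigma$ gives continuous homomorphisms
$$\mathcal C\longrightarrow T_n=\big(\operatorname{End}_S(E_0)/\mathfrak m^n\operatorname{End}_S(E_0)\big)^{W_\sigma}.$$
By cutting off and averaging, $\mathcal C$ maps onto the product of such algebras for any finite set of non-conjugate $\sigma$. So does $\mathcal H$, which is dense in $\mathcal C$.

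Let $V$ have finite length and tempered constituents, and take $H$ small enough for $V$. By Casselman's criterion $V$ is tempered, so $\mathcal C$ acts continuously on the finite-dimensional space $V^H$ ([W], III.2.2 and III.7).

The scalar families are central in $\mathcal C$, and their characters are the evaluations at conjugacy classes of $\sigma$. Decompose $V^H$ into generalized eigenspaces for them. Consider the eigenspace attached to $\sigma$. A family $\varphi$ vanishing near the class of $\sigma$ satisfies $\varphi=g^k\varphi$ for all $k$, for a scalar family $g$ vanishing at $\sigma$. Hence $\varphi$ acts as zero on this eigenspace. Its matrix coefficients are therefore distributions supported on the class of $\sigma$, and the action factors through some $T_n$.

Conversely, a $T$-module of finite length is a $T_n$-module for large $n$. Since $\mathcal H\to T_n$ is surjective, such modules have the same submodules and morphisms over $\mathcal H$ as over $T$.

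It remains to identify the simple $T$-modules. The algebra $T$ is a direct summand of the $T$-bimodule $\operatorname{End}_S(E_0)$. So a simple $T$-module $N$ is a summand of $\operatorname{End}_S(E_0)\otimes_TN$, which has a finite filtration by copies of $E_0/\mathfrak mE_0=(i_P^G\sigma)^H$. The simple $T$-modules are thus exactly the constituents of $i_P^G\sigma$. □

Twisting by an unramified character of the whole group, we obtain the same statement for every discrete $\sigma$ with $\operatorname{Re}\sigma\in a_G^*$. We shall apply it to a Levi subgroup.

&nbsp;

**3.** We return to the dominant pair $(P,\sigma)$ of Proposition 0.3, with support $z$ and height $c$. We may assume that $P\supset P_0$. Put $\nu=\operatorname{Re}\sigma$, and let $Q=LU_Q$ be as in the introduction. Then $(Q,\nu)$ is positive. The group $W_\sigma$ fixes $\nu$, so it is contained in $N_L(M)/M$.

Let $\mathcal T$, $E_0$, $T$ and $\gamma_w$ be the objects of section 2 for the group $L$ and the pair $(P\cap L,\sigma)$. Let $\mathcal M$ be the category of modules of finite length over $A=A_{\ge c}$.

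By (1), the simple objects $\pi$ of $\mathcal M$ satisfy $\|\nu_\pi\|\le\|\nu\|$. By section 1, for $V\in\mathcal M$ the constituents of $V[\nu]$ are twists of tempered representations, with real part $\nu$. By section 2, $V[\nu]$ therefore has a direct summand $j^*V$ in $\mathcal T$, with a complement that has no constituent in $\mathcal T$. In the other direction, (2) gives functors
$$j_!=i_Q^G,\quad j_*=i_{\overline Q}^G\ :\ \mathcal T\longrightarrow\mathcal M .$$

**3.1 Lemma:** *The functors $j_!$, $j^*$ and $j_*$ are exact. The first is left adjoint to $j^*$ and the last is right adjoint to it. The unit $N\to j^*j_!N$ is an isomorphism. A simple object $\pi$ of $\mathcal M$ satisfies $j^*\pi\ne0$ if and only if it belongs to $\sigma$.*

*Proof:* Exactness is clear. Bernstein's second adjunction ([R], VI.9) and Frobenius reciprocity give
$$\operatorname{Hom}_G(i_Q^GN,V)=\operatorname{Hom}_L(N,r_{\overline Q}^GV),\qquad\operatorname{Hom}_G(V,i_{\overline Q}^GN)=\operatorname{Hom}_L(r_{\overline Q}^GV,N).$$
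For $N\in\mathcal T$, only the summand $j^*V$ contributes on the right.

If $N$ is simple, then $j^*j_!N\simeq N$ by section 1. The unit is non-zero because it corresponds to the identity of $j_!N$. So it is an isomorphism, and the general case follows by exactness. The last assertion is again section 1. □

**3.2** By 3.1, $j^*$ identifies $\mathcal T$ with the quotient of $\mathcal M$ by the objects killed by $e=e_\sigma$ ([G], III.2). The functor $V\mapsto eV$ identifies this quotient with the category of modules of finite length over $B=eAe$. By uniqueness of adjoints,
$$j_!=Ae\otimes_B-,\qquad j_*=\operatorname{Hom}_B(eA,-).\tag{4}$$
The simple objects of $\mathcal T$ are the $\tau$ in the Langlands data of the $\pi$ belonging to $\sigma$. This proves 0.3 (ii).

A finitely generated $B$-module $Y$ is projective as soon as $\operatorname{Hom}_B(Y,-)$ is exact on modules of finite length. Indeed, a surjection from a finitely generated free module onto $Y$ then splits modulo every power of $z$. The splittings form an inverse system of non-empty finite-dimensional affine spaces, whose limit is non-empty.

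By (4) and the exactness of $j_*$, this applies to $eA$. It also applies to the right module $Ae$, because $j_!$ is exact and $(Ae\otimes_BN)^*=\operatorname{Hom}_{B^{op}}(Ae,N^*)$. This proves 0.3 (i).

&nbsp;

**4.** It remains to prove 0.3 (iii). Put $E=e\Delta$. It is a free $S$-module, being a direct summand of $\Delta$.

**4.1** The modules $\Delta/\mathfrak m^n\Delta$ and $\nabla/\mathfrak m^n\nabla$ are the images under $j_!$ and $j_*$ of the object $i_{P\cap L}^L(\sigma_S/\mathfrak m^n\sigma_S)$ of $\mathcal T$. Passing to the limit in (4), we get
$$\Delta=Ae\otimes_BE,\qquad\nabla=\operatorname{Hom}_B(eA,E).$$

The operators $\gamma_w$ act on $E$, $\Delta$ and $\nabla$ by functoriality. Intertwining operators are compatible with induction in stages. Hence, on $\Delta$, the operator $\gamma_w$ is a scalar multiple of $R_w$, and
$$\mathcal J_\sigma=\operatorname{End}_S(\Delta)^{W_\sigma}.$$

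The rings $T$ and $B$ have equivalent categories of modules of finite length, and both are finite over complete local rings. The equivalence is therefore given by an invertible bimodule $Y$ ([G], IV), and $E=Y\otimes_TE_0$. Take invariants in $\operatorname{End}_S(E)=Y\otimes_T\operatorname{End}_S(E_0)\otimes_TY^{-1}$. This gives
$$\operatorname{End}_S(E)^{W_\sigma}=B.\tag{5}$$

**4.2** Let $\kappa:\Delta\to\nabla$ be the map $a\otimes v\mapsto(b\mapsto ba\cdot v)$. It commutes with $A$, with $S$ and with the $\gamma_w$.

**Lemma:** *One has $J=u\kappa$ for some $u\in S^\times$.*

*Proof:* By adjunction, $\operatorname{Hom}_A(\Delta,\nabla)=\operatorname{End}_B(E)$, and $\kappa$ corresponds to the identity. The map $J$ corresponds to an $S$-linear endomorphism $u$ of $E$ that commutes with $B$.

The group $W_\sigma$ acts faithfully on $S$. By (5) and Galois descent, $B$ spans $\operatorname{End}(E\otimes\operatorname{Frac}S)$ over $\operatorname{Frac}S$. Hence $u$ is a scalar, and it lies in $S$.

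Modulo $\mathfrak m$, the map $J$ is a direct sum of the non-zero operators $I(\pi)\to I^-(\pi)$ of A.1.1. So $u$ is a unit. □

In particular $\kappa$ is invertible over $\operatorname{Frac}S$, and $\psi\mapsto\psi\circ\kappa$ is a bijection
$$\operatorname{Hom}_S(\nabla,\Delta)^{W_\sigma}\xrightarrow{\ \sim\ }\Lambda_\sigma .\tag{6}$$

**4.3** Define
$$\theta:Ae\otimes_B\operatorname{End}_S(E)\otimes_BeA\longrightarrow\operatorname{Hom}_S(\nabla,\Delta),\qquad\theta(a\otimes t\otimes b)(\xi)=a\otimes t\,\xi(b).$$
This map is bijective, because $Ae$ and $eA$ are finitely generated projective $B$-modules. It is also $W_\sigma$-equivariant. Taking invariants and using (5), we obtain
$$Ae\otimes_BeA\xrightarrow{\ \sim\ }\operatorname{Hom}_S(\nabla,\Delta)^{W_\sigma}.$$

For $a'\otimes v\in\Delta$, one has
$$\theta(a\otimes1\otimes b)\,\kappa(a'\otimes v)=a\otimes ba'v=aba'\otimes v .$$
So the composite of this isomorphism with (6) sends $a\otimes b$ to the action of $ab$ on $\Delta$. It is a bijection onto $\Lambda_\sigma$, and it factors through the surjection $Ae\otimes_BeA\to AeA$. Both maps
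$$Ae\otimes_BeA\longrightarrow AeA\longrightarrow\Lambda_\sigma$$
are therefore bijective.

In the same way,
$$\operatorname{End}_S(\Delta)=Ae\otimes_B\operatorname{End}_S(E)\otimes_B\operatorname{Hom}_{B^{op}}(Ae,B).$$
Taking invariants gives $\mathcal J_\sigma=\operatorname{End}_{B^{op}}(Ae)$. This completes the proof of Proposition 0.3. □

&nbsp;
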